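# A Kummer construction in every dimension, and hyperkähler metrics on Hilbert schemes of gravitational instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biquard and Minerbe constructed Ricci-flat Kähler metrics on the minimal resolutions of certain noncompact orbifold surfaces. We extend their theorem to all dimensions, to singular sets that are non-isolated and reach infinity, and to Kähler classes that need not be close to the orbifold class. The volume growth need not be Euclidean, and no model metrics for the singularities are used. As an application, the Hilbert scheme of $k$ points on any ALE, ALF, ALG or ALH gravitational instanton, in any of its complex structures, carries complete hyperkähler metrics.

## 1. Introduction

### 1.1 Previous results

Biquard and Minerbe [BM] consider Ricci-flat Kähler orbifold surfaces $(X,\omega_0)$ that are certain finite quotients of $\mathbb R^m\times\mathbb T^{4-m}$ or of the Taub–NUT space. For small $t>0$, their main theorem gives a Ricci-flat Kähler metric on the minimal resolution. It lies in the class $[\omega_0]-t\sum a_j[E_j]$ and is asymptotic to $\omega_0$. The strongest related results I know fall into three groups.

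* **Compact singular set.** Surfaces are now well understood [He, Au, CC]. In higher dimensions, Santoro [Sa] treats small classes when the singularities lie in a compact set. Wang [W2] treats all Kähler classes on resolutions of $(\mathbb C\times K)/\mathbb Z_l$, where $K$ is a compact Calabi–Yau manifold with $b_1=0$ and $\mathbb Z_l$ acts faithfully on $\mathbb C$. See also [HHN, Mi] for cylindrical and ALF ends. These higher-dimensional results use the method of Tian–Yau and Hein [TY, He], which needs a Ricci potential decaying at infinity.
* **Euclidean volume growth.** Singular sets reaching infinity were treated by Joyce [Jo] for $\mathbb C^n/G$, and by Conlon–Degeratu–Rochon [CDR] for further cones. Liu [Liu] recently proved a general existence theorem with a prescribed singular asymptotic cone.
* **Hilbert schemes.** Hilbert schemes of points on compact hyperkähler surfaces are hyperkähler [Be]. The noncompact question is raised, for example, in [Bi]. Quotient constructions cover ALE surfaces [Na], cyclic ALF surfaces [Ch, Hat], and certain two-dimensional Hitchin systems [Gr].

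I know of no general existence theorem when the singular set is noncompact and the volume growth is less than Euclidean. We prove one here.

### 1.2 Results

Let $(M,\omega_0)$ be a connected complete Ricci-flat Kähler manifold of complex dimension $n\ge2$ with positive injectivity radius. Let $G$ be a finite group of holomorphic isometries whose stabilisers act on tangent spaces through $SU(n)$. Let $\Sigma\neq\emptyset$ be the set of points with nontrivial stabiliser, and put
$$X=M/G,\qquad \rho=\operatorname{dist}(\cdot,\Sigma).$$
Let $\pi:Y\to X$ be a crepant resolution, with $E=\pi^{-1}(\Sigma/G)$. Then $\pi^*\omega_0^n$ extends to a smooth positive volume form $\Omega$ on $Y$. Any Kähler form with this volume form is Ricci-flat.

Write $P_s=e^{s\Delta}$ for the heat semigroup of $M$, and $\|\cdot\|$ for the sup norm. Consider the conditions
$$\operatorname{vol}\big(B(x,r)\cap\{\rho\le1\}\big)\le Cr^{-d}\operatorname{vol}B(x,r)\qquad(x\in M,\ r\ge1),\tag{$T_d$}$$
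$$\|\nabla^2P_sg\|\le Cs^{-b/2}\|g\|\qquad(g\in L^\infty(M),\ s\ge1).\tag{$H_b$}$$
We call $\Sigma$ **thin** if either $(T_d)$ holds for some $d>1$, or $(T_1)$ holds together with $(H_b)$ for some $b>1$.

A Kähler form has *bounded geometry* if every point is the centre of a holomorphic chart onto a fixed ball in which the metric is uniformly equivalent to the Euclidean one, with uniformly bounded derivatives of each order. A Kähler form $\omega$ on $Y$ is **admissible** if:

* **(A1)** it has bounded geometry, and $f=\log(\Omega/\omega^n)$ is bounded with all derivatives;
* **(A2)** $\omega=\omega_0$ on $\{\rho\ge\rho_0\}$ for some $\rho_0>0$;
* **(A3)** $\pi:(Y,\omega)\to(X,\omega_0)$ is uniformly continuous, and preimages of unit balls have uniformly bounded diameter.

No smallness is required. If $\Sigma$ is compact, every Kähler form equal to $\omega_0$ outside a compact set is admissible.

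A **polarising divisor** is a finite sum $D=\sum c_lD_l$ with real $c_l>0$. Each $D_l$ is required to be an effective integral divisor supported in $E$, with bounded coefficients, such that $\mathcal O(-D_l)$ is $\pi$-ample.

**Theorem 1.** *Suppose that $\Sigma$ is thin.*

*(a) Every admissible form $\omega$ is cohomologous to a complete Ricci-flat Kähler form $\hat\omega$ such that, for some $\delta>0$ and all $l\ge0$,*
$$\hat\omega^n=\Omega,\qquad C^{-1}\omega\le\hat\omega\le C\omega,\qquad|\nabla^l(\hat\omega-\omega)|_\omega\le C_l(1+\rho)^{-\delta}.$$

*(b) If $D$ is a polarising divisor, then $\pi^*[\omega_0]-t[D]$ contains an admissible form for every small $t>0$.*

*(c) If $M$ is hyperkähler and $G$ preserves the hyperkähler structure, then the metrics obtained from (a) and (b) are hyperkähler.*

**Corollary 2.** *Theorem 1 applies whenever $M$ is isometric to $\mathbb R^m\times K$ with $K$ compact and $\rho$ is unbounded. In particular, it applies to every flat orbifold $(\mathbb R^m\times\mathbb T^{2n-m})/G$ as above with $\rho$ unbounded.*

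If $\rho$ is bounded, there is no region in which to be asymptotic to $\omega_0$, so that restriction is unavoidable.

For example, let $Z=\mathbb R^m\times\mathbb T^{4-m}$ with $m=1,2,3$. The zero fibre of the sum map $Z^{[k+1]}\to Z$ is a crepant resolution of $(\mathbb R^{mk}\times\mathbb T^{(4-m)k})/S_{k+1}$. These noncompact generalised Kummer varieties therefore carry complete hyperkähler metrics. The case $k=1$ gives the resolutions of $Z/\pm$ in [BM].

**Theorem 3.** *Let $Z$ be a hyperkähler gravitational instanton of type ALE, ALF, ALG or ALH, with volume growth $r^m$, where $m=4,3,2,1$ respectively. Fix any of its compatible complex structures, and let $k\ge2$. Let $\pi:Z^{[k]}\to Z^k/S_k$ be the Hilbert scheme (Douady space) of $k$ points, with exceptional divisor $E$.*

*For every small $t>0$, the class $\pi^*[\omega_0]-t[E]$ contains a complete hyperkähler metric. It has bounded geometry and volume growth $r^{mk}$, and it is asymptotic to the product metric $\omega_0$ as in Theorem 1(a). If $Z$ is simply connected and not flat, its holonomy is exactly $Sp(k)$.*

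Theorem 1 contains the main theorem of [BM]. Their flat orbifolds fall under Corollary 2, and their Taub–NUT quotients satisfy $(T_3)$. On their surfaces, $D=\sum a_jE_j$ is polarising exactly when $D\cdot E_j<0$ for all $j$, which is necessary for the class to be Kähler.

To my knowledge, Theorem 3 is new for ALH spaces, for dihedral ALF spaces including the Atiyah–Hitchin manifold, and for general ALG spaces.

The exponent $\delta$ is not sharp, and [BM] obtain better rates in their examples. I do not determine the largest allowed $t$. The types ALG\* and ALH\*, which have zero injectivity radius, are not covered.

### 1.3 Method

Following Tian and Yau [TY], we solve $(\omega+dd^cu)^n=e^{\epsilon u}\Omega$ and let $\epsilon\to0$. Here the Ricci potential does not decay along $\Sigma$, and $u$ need not stay bounded. We show instead that $u=V+W$, with $dd^cV$ small and $W$ bounded uniformly in $\epsilon$. This suffices for the second-order estimate.

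The decomposition is found by descending from scale $\epsilon^{-1/2}$ to a fixed scale. This is in the spirit of large-scale regularity theory [AL]; a different iteration over scales appears in [Liu]. Each step combines an energy estimate with Błocki's local argument [Bl].

## 2. Preliminaries

We set $dd^c=2i\partial\bar\partial$, so that $\operatorname{tr}_{\omega_0}dd^c=\Delta=\operatorname{div}\nabla$. Functions on $X$ are $G$-invariant functions on $M$. We identify almost everywhere defined functions on $X$ and $Y$, and integrate against $\Omega$. The ball of radius $r$ about $0\in\mathbb C^n$ is $\mathbb B_r$. Constants never depend on $\epsilon$, on the scale $R$, or on a base point.

The manifold $M$ has bounded geometry [An], [TY, Prop. 1.2], and its volume is doubling. We use two further standard facts.

**(F1)** By Li–Yau [LY], the heat kernel of $M$ is at most $C\operatorname{vol}B(x,\sqrt s)^{-1}e^{-\operatorname{dist}(x,y)^2/5s}$. Their differential inequality, applied to $P_s(2\|g\|\pm g)$, gives
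$$\|\nabla P_sg\|\le Cs^{-1/2}\|g\|,\qquad\|\Delta P_sg\|\le Cs^{-1}\|g\|.$$

**(F2)** If $v$ is smooth and $|dd^cv|\le\mu$ on a ball in $\mathbb C^n$, then on a smaller concentric ball there is a pluriharmonic $h$ with $\|v-h\|_{C^1}\le C\mu$. This follows from the Poincaré lemma, the $L^2$ estimate for $\bar\partial$, and interior estimates for the Laplacian.

By (F1) and interior parabolic estimates, $(H_1)$ always holds. Both $(T_d)$ and $(H_b)$ weaken as the exponents decrease. We may therefore assume that they hold with
$$1\le d,b\le 5/4,\qquad d+b>2.$$
By doubling and a covering argument, $(T_d)$ also holds for $\{\rho\le L\}$, with a constant depending on $L$.

**Lemma 4 (uniform orbifold charts).** *For each $x\in M$ there are a subgroup $H\subset G$, an $H$-invariant neighbourhood $U$ of $x$, and a biholomorphism $z:U\to\mathbb B_6$ with $|z(x)|<1$, such that $gU\cap U=\emptyset$ for $g\notin H$. In this chart $H$ acts unitarily, and $\omega_0$ satisfies bounded geometry estimates independent of $x$.*

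*Proof.* Fix a small $r_0$. For one of the radii $r=100^{-i}r_0$ with $1\le i\le|G|$, no displacement $\operatorname{dist}(x,gx)$ lies in $(r,100r]$. Then $H=\{g:\operatorname{dist}(x,gx)\le r\}$ is a subgroup. It fixes the centre of mass $o$ of $Hx$, and $\operatorname{dist}(o,x)\le r$.

Take a uniform holomorphic chart $z'$ centred at $o$, with values in $T_oM$ and $dz'_o=\mathrm{id}$. For small $r_0$, the average $z''=|H|^{-1}\sum_h(dh_o)^{-1}z'\circ h$ is an equivariant 2-bi-Lipschitz chart on $B(o,100r)$. Put $z=z''/3r$ and $U=\{|z|<6\}$. Then $U\subset B(x,37r)$, which gives the disjointness. ∎

Until the end of Section 5, fix an admissible $\omega$ and put $N=\{\rho\le\rho_0+3\}$. Balls and gradients on $Y$ refer to $\omega$. Applying (A3) along geodesics gives, for $r\ge1$,
$$\pi B(y,r)\subset B(\pi y,Cr),\qquad\pi^{-1}B(\pi y,r)\subset B(y,Cr).\tag{1}$$
In particular, $\operatorname{vol}B(y,r)\le Cr^{2n}$ on $Y$.

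A smooth invariant function on $M$ need not be smooth on $Y$. The next lemma corrects this.

**Lemma 5.** *Let $v$ be smooth and $G$-invariant on $M$, with $\|dd^cv\|\le\mu$. There is a smooth function $V$ on $Y$ with $V=v$ outside $N$ and*
$$|V-v|+|dd^cV|_\omega\le C\mu.$$

*Proof.* Apply (F2) in the charts of Lemma 4 and average over $H$. This gives $r_1>0$ and, on every ball $B(x,r_1)\subset X$, a pluriharmonic $h_x$ with $|v-h_x|+|\nabla(v-h_x)|\le C\mu$. Its pull-back to $Y$ is continuous, and pluriharmonic off $E$, hence pluriharmonic.

By (A3), choose $r_2>0$ with $\pi B(y,2r_2)\subset B(\pi y,r_1)$ for all $y$. Take a partition of unity $\chi_i$ on $Y$, subordinate to balls $B(y_i,r_2)$, with bounded overlap and bounded derivatives. Put $h_i=h_{\pi y_i}$ and $V'=\sum\chi_ih_i$. Then $|V'-v|\le C\mu$ everywhere, and $|\nabla(V'-v)|\le C\mu$ on $\{\rho>\rho_0\}$.

If $y\in B(y_i,r_2)\cap B(y_j,r_2)$, then $h_i-h_j$ is pluriharmonic and $O(\mu)$ on $B(y,r_2)$. Its derivatives at $y$ are therefore $O(\mu)$. Hence
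$$dd^cV'=dd^c\sum_i\chi_i(h_i-h_j)=O(\mu).$$
Take $V=v+\chi(V'-v)$, where $\chi$ has bounded derivatives, equals $1$ on $\{\rho\le\rho_0+1\}$, and vanishes outside $N$. ∎

For $R\ge1$, put
$$\mathcal E_R(\zeta)=\int\big(|\nabla\zeta|^2+R^{-2}\zeta^2\big).$$
Let $F$ be a bounded function and $U$ an open subset of $X$ or $Y$. Define $[F]_U$ to be the least $A$ such that
$$\Big|\int F\zeta^2\Big|\le A\,\mathcal E_R(\zeta)$$
for all Lipschitz $\zeta$ with compact support in $U$. The scale $R$ is suppressed in this notation. Note that $[F]_U\le R^2\|F\|$, and that $|F|\le F'$ implies $[F]_U\le[F']_U$.

**Lemma 6.**

1. *In general, $[F]_Y\le C([F]_X+R\|F\|)$.*
2. *If $F\ge0$, then $[F]_Y\le C([F]_X+\|F\|)$.*
3. *$[1_N]_Y\le CR^{2-d}$.*

*Proof.* Take a maximal 1-separated set $\{x_i\}\subset X$ and a uniformly Lipschitz partition of unity $\chi_i$ subordinate to the balls $B(x_i,2)$. By (1), the sets $\pi^{-1}B(x_i,2)$ lie in balls $B_i\subset Y$ of a fixed radius, and these balls have bounded overlap.

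Given $\zeta$ on $Y$, let $\zeta_i$ be its mean on $B_i$, and define $\bar\zeta=\sum\zeta_i\chi_i$ on $X$. Almost everywhere,
$$\zeta-\bar\zeta=\sum(\zeta-\zeta_i)\chi_i,\qquad\nabla\bar\zeta=\sum(\zeta_i-\zeta)\nabla\chi_i.$$
The Poincaré inequality on the balls $B_i$ gives
$$\|\zeta-\bar\zeta\|_{L^2}+\|\nabla\bar\zeta\|_{L^2(X)}\le C\|\nabla\zeta\|_{L^2(Y)}.$$
Thus $\mathcal E_R(\bar\zeta)\le C\mathcal E_R(\zeta)$ and $\int|\zeta^2-\bar\zeta^2|\le CR\,\mathcal E_R(\zeta)$. This proves part 1. Part 2 follows from $\zeta^2\le2\bar\zeta^2+2(\zeta-\bar\zeta)^2$.

For part 3, sum the Gaussian bound in (F1) over dyadic annuli and use $(T_d)$. This gives $P_s1_N\le Cs^{-d/2}$ on $M$. The positive $C^1$ function $g=\int_0^\infty e^{-s/R^2}P_s1_N\,ds$ therefore satisfies
$$g\le CR^{2-d},\qquad(R^{-2}-\Delta)g=1_N.$$
Testing this equation against $\zeta^2/g$ gives $\int_N\zeta^2/g\le\mathcal E_R(\zeta)$. So $[1_N]_X\le CR^{2-d}$, and part 2 applies. ∎

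## 3. A nonlinear estimate at one scale

**Proposition 7.** *For every $\Lambda\ge1$ there is a constant $C$ with the following property. Let $R\ge C$, $A\ge1$ and $p\in Y$. Let $\omega'$ and $\tilde\omega=\omega'+dd^cW$ be Kähler forms on $Y$, with $W$ smooth, such that*
$$\tilde\omega^n-\omega'^n=(\kappa R^{-2}W+F)\,\Omega.$$
*Assume that the functions $W,\kappa,F$ and the form $\omega'$ satisfy*
$$\tfrac12\omega\le\omega'\le2\omega,\qquad|W|\le\Lambda R^2,\qquad\Lambda^{-1}\le\kappa\le\Lambda,\qquad|F|\le\Lambda.$$
*If $[F]_{B(p,R^5)}\le A$, then $|W(p)|\le CA\log R$.*

*Proof.* **Localisation.** By bounded geometry there is a smooth $\theta$ with $0\le\theta-\operatorname{dist}(p,\cdot)\le2$ and $|\nabla^2\theta|\le C$. Choose $\tau=\pm1$ with $\tau W(p)=|W(p)|$, and put
$$h=\tau W-R^{-2}\theta,\qquad\omega''=\omega'+\tau R^{-2}dd^c\theta.$$
Then $\tilde\omega=\omega''+\tau\,dd^ch$, and $\frac14\omega\le\omega''\le4\omega$ for large $R$. The form $\Theta=\sum_{i=0}^{n-1}\tilde\omega^i\wedge\omega''^{\,n-1-i}$ is closed and at least $\omega''^{\,n-1}$. Moreover,
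$$dd^ch\wedge\Theta=\tau(\tilde\omega^n-\omega''^n)\ge(\kappa R^{-2}\tau W+\tau F-C_1R^{-2})\,\Omega.$$
Put $\ell=\Lambda(A+C_1+1)$ and $h_+=\max(h-\ell,0)$. Since $\tau W\ge h$,
$$dd^ch\wedge\Theta\ge\big((A+1)R^{-2}+\tau F\big)\Omega\qquad\text{on }\{h>\ell\}.$$
The support of $h_+$ lies in $B(p,\Lambda R^4)\subset B(p,R^5)$ and has volume at most $CR^{8n}$.

**Energy estimate.** Let $\Phi$ be smooth and increasing on $[0,\infty)$, with $\Phi(0)=0$. Multiply the last inequality by $\Phi(h_+)$ and apply Stokes' theorem. For a fixed $c_0>0$, we get
$$c_0\int\Phi'(h_+)|\nabla h_+|^2+(A+1)R^{-2}\int\Phi(h_+)\le\Big|\int F\,\Phi(h_+)\Big|.\tag{2}$$
Taking $\Phi(x)=x$ gives $\int|\nabla h_+|^2\le CR^{8n+2}$.

Next take $\Phi(h_+)=\zeta^2$, where $\zeta=e^{qh_+}-1$ and $q=c_0/A$. By hypothesis, the right side of (2) is at most
$$c_0q\int e^{2qh_+}|\nabla h_+|^2+AR^{-2}\int\zeta^2.$$
Using $x(2-x)\le1$, we obtain
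$$R^{-2}\int\zeta^2\le c_0q\int e^{qh_+}(2-e^{qh_+})|\nabla h_+|^2\le c_0q\int|\nabla h_+|^2.$$
Consequently,
$$\int(e^{qh_+}-1)^2\le CR^{8n+4}.\tag{3}$$

**Near the maximum.** The function $h$ tends to $-\infty$, so it has a maximum point. Work on the closed unit ball of a uniform chart centred there. Put $\varphi=\max h-h$, so that $\varphi\ge0$ and $\varphi(0)=0$. We claim that
$$\operatorname{vol}\{\varphi\le C\}\ge C^{-1}.\tag{4}$$

If $\tau=1$, then $dd^c\varphi\le\omega''$, so the Euclidean Laplacian of $\varphi$ is bounded above. The mean of $\varphi$ on the ball is then bounded, and (4) follows.

If $\tau=-1$, we follow [Bl]. Fix $\eta>0$ with $\eta\,dd^c|z|^2\le\frac14\omega$, and put $\psi=\varphi+\eta|z|^2$. For each $\xi\in\mathbb R^{2n}$ with $|\xi|<\eta/2$, the function $\psi-\xi\cdot z$ attains its minimum in the interior. At that point $D\psi=\xi$, $D^2\psi\ge0$ and $\varphi\le\eta$.

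Wherever $D^2\psi\ge0$, we have $0\le dd^c\psi\le\tilde\omega$. Since $\tilde\omega^n\le C\Omega$, the standard inequality between the real and complex Hessians gives
$$\det D^2\psi\le C\det(\psi_{i\bar j})^2\le C$$
at such points. The area formula for $D\psi$ now proves (4).

Combining (3) and (4) gives $\max h\le\ell+C+Cq^{-1}\log R\le CA\log R$. Finally, $|W(p)|\le h(p)+2$. ∎

## 4. Descent through the scales

Let $0<\epsilon\le1$. By (A1) and the theorem of Cheng and Yau [CY, Thm. 4.4], there is a smooth $u=u_\epsilon$, bounded with all derivatives, such that $\omega_\epsilon=\omega+dd^cu$ is uniformly equivalent to $\omega$ and
$$\omega_\epsilon^n=e^{\epsilon u}\Omega.\tag{5}$$
These bounds depend on $\epsilon$. The maximum principle gives the uniform bound $\|\epsilon u\|\le\|f\|$.

Fix $\lambda\in(0,\frac14]$. Let $a=a(\lambda)$ be the midpoint of the interval $(2-d,\ 1+\lambda(b-1))$, which is nonempty because $d>1$ or $b>1$. Then
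$$2\lambda<2-d<a<b,\qquad a-1<\lambda(b-1)\le\lambda.\tag{6}$$
Put $R_j=2^{-j}\epsilon^{-1/2}$.

**Proposition 8.** *There are constants $R_*$ and $C$, depending on $\lambda$ but not on $\epsilon$, with the following property. For every $J\ge0$ with $R:=R_J\ge R_*$, we can write $u=V+W$, with $V$ and $W$ smooth on $Y$, such that*

1. $|dd^cV|_\omega\le CR^{a-b}$ *and* $\frac12\omega\le\omega+dd^cV\le2\omega$;
2. $\|W\|\le R^a$;
3. $|W|\le CR^{3\lambda}$ *on* $\{\rho\ge2R^5\}$.

*For $J=0$ we can take $V=0$, so that $\|u\|\le R_0^a$.*

*Proof.* Regard $u$ as an invariant element of $L^\infty(M)$. Define recursively
$$w_0=u,\qquad v_j=3R_j^{-2}\int_0^\infty e^{-4s/R_j^2}P_sw_j\,ds,\qquad w_{j+1}=w_j-v_j.$$
Since $(4R_j^{-2}-\Delta)v_j=3R_j^{-2}w_j$, we have
$$\Delta v_j=R_j^{-2}w_j-R_{j+1}^{-2}w_{j+1}.\tag{7}$$
We prove the proposition by induction on $J$, together with the bound
$$\|w_J\|\le R_J^a.\tag{8}$$
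The constants $C$ below depend on neither $J$ nor $R_*$.

**The case $J=0$.** Take $V=0$ and $W=u$. Equation (5) has the form required in Proposition 7, with
$$\omega'=\omega,\qquad\kappa=\frac{e^{\epsilon u}-1}{\epsilon u},\qquad F=1-e^{-f}.$$
Since $|F|\le C1_N$, Lemma 6 and Proposition 7 give $\|u\|\le CR^{2-d}\log R$. This is at most $R^a$ if $R_*$ is large. If $\rho(p)\ge2R^5$, then $B(p,R^5)$ misses $N$, and so $|u(p)|\le C\log R$.

**The inductive step: definition of $V$.** Let $J\ge1$, and assume (8) for all $j<J$. Since $\|v_j\|\le\|w_j\|$, we have the preliminary bound $\|w_J\|\le CR^a$.

Put $\tilde v_j=P_1v_j$. For $j<J$, the definition of $v_j$, together with (F1), (7) and $(H_b)$, gives
$$\|\nabla\tilde v_j\|\le CR_j^{a-1},\qquad\|\Delta\tilde v_j\|\le CR_j^{a-2},\qquad\|\nabla^2\tilde v_j\|\le CR_j^{a-b}.\tag{9}$$
Let $v=\sum_{j<J}v_j=u-w_J$ and $\tilde v=P_1v$. Since $a<b$, summing (9) gives $\|\nabla^2\tilde v\|\le CR^{a-b}$. Summing (7) gives
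$$\epsilon u=\Delta v+R^{-2}w_J.\tag{10}$$
We know that $\|\epsilon u\|\le R_0^{a-2}\le R^{a-2}$, so $\|\Delta v\|\le CR^{a-2}$. From $\tilde v-v=\int_0^1P_s\Delta v\,ds$, $\Delta\tilde v=P_1\Delta v$ and (F1), we get
$$\|v-\tilde v\|+\|\nabla(v-\tilde v)\|+\|\Delta(v-\tilde v)\|\le CR^{a-2}.\tag{11}$$

Apply Lemma 5 to $\tilde v$ to obtain $V$. Put $W=u-V$ and $\omega'=\omega+dd^cV$. Assertion 1 holds if $R_*$ is large, and $\|W-w_J\|\le C$.

**The error term.** Define $F$ by $\omega_\epsilon^n-\omega'^n=(R^{-2}W+F)\Omega$. By (10),
$$e^{\epsilon u}=1+\Delta v+R^{-2}w_J+O(R^{2a-4}).$$
Outside $N$ we have $\omega'=\omega_0+dd^c\tilde v$, so on all of $Y$
$$\omega'^n/\Omega=1+\Delta\tilde v+O\big(|\nabla^2\tilde v|^2+1_N\big).$$
Subtracting, we find that almost everywhere
$$F=\Delta(v-\tilde v)+O\big(R^{-2}+R^{2a-4}+|\nabla^2\tilde v|^2+1_N\big).\tag{12}$$
Here the derivatives of $v$ and $\tilde v$ are taken on $M$. In particular, $F$ is uniformly bounded. We estimate $[\,\cdot\,]_Y$ term by term.

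Integration by parts gives $[\Delta(v-\tilde v)]_X\le R\|\nabla(v-\tilde v)\|$. By (11) and Lemma 6(1),
$$[\Delta(v-\tilde v)]_Y\le CR^{a-1}\le CR^{2\lambda}.$$
The constant terms in (12) contribute at most $C(1+R^{2a-2})\le CR^{2\lambda}$.

For the Hessian term, integrate Bochner's formula on the Ricci-flat manifold $M$ against $\zeta^2$. For smooth $g$, this gives
$$\int\zeta^2|\nabla^2g|^2\le C\int\big(|\nabla\zeta|^2|\nabla g|^2+\zeta^2(\Delta g)^2\big).$$
This inequality and (9), with $R_j\ge R$, give the first bound below. The second comes directly from the last estimate in (9).
$$\|\zeta\nabla^2\tilde v_j\|_{L^2}\le CR_j^{a-1}\mathcal E_R(\zeta)^{1/2},\qquad\|\zeta\nabla^2\tilde v_j\|_{L^2}\le CR\,R_j^{a-b}\mathcal E_R(\zeta)^{1/2}.$$
Their geometric mean with weights $1-\lambda$ and $\lambda$ is
$$CR^\lambda R_j^{\,a-1-\lambda(b-1)}\mathcal E_R(\zeta)^{1/2}.$$
By (6), the exponent of $R_j$ is negative. Summing over $j<J$ gives $[\,|\nabla^2\tilde v|^2]_X\le CR^{2\lambda}$. Lemma 6(2) gives the same bound on $Y$.

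Finally, Lemma 6(3) handles $1_N$. Altogether,
$$[F]_Y\le CR^{2-d},\qquad[F]_{B(p,R^5)}\le CR^{2\lambda}\quad\text{if }\rho(p)\ge2R^5.$$

**Closing the induction.** Proposition 7 applies with $\kappa=1$. It gives assertion 3, and also
$$\|W\|+\|w_J\|\le CR^{2-d}\log R.$$
Since $a>2-d$, the right side is at most $R^a$ once $R_*$ is large. This proves assertion 2 and (8). ∎

## 5. Proof of Theorem 1(a)

**Uniform equivalence.** Take $\lambda=\frac14$. For small $\epsilon$, choose $J$ with $R_*\le R_J<2R_*$. Proposition 8 gives $u=V+W$ with $\omega+dd^cV\ge\frac12\omega$ and $\|W\|\le C$.

By (5), $\operatorname{Ric}\omega_\epsilon=-\frac\epsilon2(\omega_\epsilon-\omega)\ge-\omega_\epsilon$. Put $S=\operatorname{tr}_{\omega_\epsilon}\omega$. The Chern–Lu inequality and the identity $dd^cW=\omega_\epsilon-(\omega+dd^cV)$ give
$$\Delta_{\omega_\epsilon}\log S\ge-C-CS,\qquad\Delta_{\omega_\epsilon}W\le n-\tfrac12S.$$
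For a large fixed $B$, it follows that $\Delta_{\omega_\epsilon}(\log S-BW)\ge S-C$. The function $\log S-BW$ is bounded, so the Omori–Yau maximum principle gives $S\le C$. Since $\omega_\epsilon^n/\omega^n$ is uniformly bounded,
$$C^{-1}\omega\le\omega_\epsilon\le C\omega.\tag{13}$$

**Higher derivatives.** In a uniform chart, use (F2) and (13) to write $u=h+u'$, with $h$ pluriharmonic and $\|u'\|_{C^1}\le C$. The pluriharmonic function $\epsilon h$ is uniformly bounded, so its interior derivatives are too. Thus $u'$ has bounded Laplacian and solves
$$(\omega+dd^cu')^n=e^{\epsilon u'+\epsilon h+f}\omega^n,$$
whose right side is uniformly Lipschitz. The complex Evans–Krylov estimate [W1] and Schauder theory give
$$|\nabla^l\omega_\epsilon|_\omega\le C_l.\tag{14}$$

**Decay.** We use the following De Giorgi–Moser estimate on the noncompact Ricci-flat manifold $M$. If $\mathcal L=\operatorname{div}(\mathcal A\nabla\,\cdot)$, with $\mathcal A$ symmetric and uniformly elliptic, and $r\ge2$, then
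$$\operatorname*{osc}_{B(p,1)}W\le Cr^{-\alpha}\sup_{B(p,r)}|W|+Cr^2\sup_{B(p,r)}|\mathcal LW|.\tag{15}$$
Here $C$ and $\alpha\in(0,1)$ depend only on $n$ and the ellipticity constants. For $\mathcal LW=0$ this is the Hölder estimate of [SC]. The general case follows by subtracting the solution with zero boundary values, which is bounded by Moser iteration.

Let $\Theta=\sum_i\omega_\epsilon^i\wedge\omega'^{\,n-1-i}$, where $\omega'$ is any Kähler form with $\frac12\omega\le\omega'\le2\omega$. Since $\Theta$ is closed, $\mathcal LW=(dd^cW\wedge\Theta)/\omega_0^n$ is an operator of the above type outside $N$. Its ellipticity constants, and hence $\alpha$, are fixed by (13).

Put $\nu=b-a(\frac14)\in(0,1)$. We now apply Proposition 8 a second time, with $\lambda=\alpha\nu/24$. Note that $b-a(\lambda)\ge\nu$.

Given $p$ with $\rho(p)$ large, and $\epsilon$ small enough, choose $R=R_J$ with $3R^5\le\rho(p)<3(2R)^5$. Take $\omega'=\omega+dd^cV$ and lift to $M$. On $B(p,R)$ we have
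$$|W|\le CR^{\alpha\nu/8},\qquad|dd^cV|\le CR^{-\nu},\qquad|\mathcal LW|=|e^{\epsilon u}-\omega'^n/\omega_0^n|\le CR^{-\nu}.$$
With $r=R^{\nu/4}$, estimate (15) gives $\operatorname{osc}_{B(p,1)}W\le CR^{-\alpha\nu/8}$.

Hence $\omega_\epsilon-\omega=dd^cV+dd^c(W-W(p))$ is $O(R^{-\alpha\nu/8})$ in the Sobolev space $H^{-2}$ of a uniform chart at $p$. Interpolating with (14), we get
$$|\nabla^l(\omega_\epsilon-\omega)|(p)\le C_lR^{-\alpha\nu/16}\le C_l'\,\rho(p)^{-\alpha\nu/80}.$$

**The limit.** By (13) and (14), $\omega_\epsilon$ converges in $C^\infty_{\rm loc}$ to a Kähler form $\hat\omega$ along a sequence $\epsilon\to0$. All the estimates pass to the limit, and (13) shows that $\hat\omega$ is complete. Since $\|\epsilon u\|\le R_0^{a-2}\to0$, we have $\hat\omega^n=\Omega$. The forms $\hat\omega$ and $\omega$ have the same periods on compact cycles, so they are cohomologous. ∎

## 6. Proof of Theorem 1(b)

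We glue local potentials by Richberg's method, keeping the estimates uniform along $\Sigma$. We need one elementary fact.

**(P)** Given a nowhere dense analytic subset of a complex manifold, every point is the centre of arbitrarily small polydiscs whose distinguished boundaries miss that subset. So, near any point, a holomorphic function or form is bounded in terms of its values on a fixed compact set disjoint from the subset.

**Step 1: there are finitely many local models.** Up to unitary equivalence, only finitely many linear actions of groups $H$ occur in Lemma 4. For each, fix a resolution $Q\to\mathbb C^n/H$.

The form $dz_1\wedge\dots\wedge dz_n$ is holomorphic on $Q$, and it vanishes nowhere on the part of $Y$ over the chart. On a common resolution, it vanishes along every divisor contracted in $Q$. So every exceptional prime divisor of $Y$ over the chart is also a divisor of $Q$ over the chart. Only finitely many exceptional prime divisors of $Q$ meet the preimage of $\overline{\mathbb B}_5/H$.

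The ideals $\pi_*\mathcal O(-\ell D_1)$, for $\ell\ge0$, are defined by orders of vanishing along these divisors. Since $-D_1$ is $\pi$-ample, $Y$ is the relative Proj of their direct sum. The coefficients of the $D_l$ are bounded integers. Hence $(Y,(D_l))$, restricted over $\mathbb B_5/H$, is isomorphic over $\mathbb B_5/H$ to one of finitely many models.

Choose charts $z_i$ as in Lemma 4, with bounded overlap, such that the sets $\{|z_i|<2\}$ cover $X$. Let $Y^i_r\subset Y$ be the preimage of $\{|z_i|<r\}$.

**Step 2: local Kähler forms.** Choose $\ell$ such that every $\mathcal O(-\ell D_l)$ is relatively very ample over a neighbourhood of $\overline{\mathbb B}_4/H$ in every model. In each model, fix invariant holomorphic functions $f_{l\mu}$ that generate this line bundle and give a relative embedding. Fix also generators $g_\mu$ of $\mathbb C[z]^H$, and put
$$\psi=\sum_l\frac{c_l}{4\pi\ell}\log\sum_\mu|f_{l\mu}|^2+\sum_\mu|g_\mu|^2.$$
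This gives functions $\psi_i$ on $Y^i_4$ with $dd^c\psi_i=\gamma_i+[D]$, where $\gamma_i$ is a Kähler form and $[D]$ is the current of integration.

Let $y\in Y^i_3\cap Y^j_3$. A $\gamma_i$-ball of uniform radius about $y$ lies in $Y^i_4\cap Y^j_4$, and the functions $f^j_{l\mu}$ and $g^j_\mu$ are uniformly bounded on it. Divide $f^j_{l\mu}$ by a local equation of $\ell D_l$, chosen from a fixed finite list for the $i$-th model. By (P), the holomorphic quotient is uniformly bounded on a smaller ball. So $\sum_\mu|f^j_{l\mu}|^2\le C\sum_\mu|f^i_{l\mu}|^2$ near $y$, and the reverse inequality holds by symmetry.

Cauchy's estimates now show that $\psi_i-\psi_j$ is smooth and uniformly bounded with all derivatives on $Y^i_3\cap Y^j_3$. In particular, $\gamma_i$ and $\gamma_j$ define uniformly equivalent $C^l$ norms there, for every $l$.

**Step 3: gluing.** Let $\varphi_i$ be invariant potentials for $\omega_0$ on $\{|z_i|<5\}$, uniformly bounded in $C^1$. Let $\beta$ be a radial cut-off function, equal to $1$ on $\mathbb B_2$ and $0$ outside $\mathbb B_{5/2}$. Fix $\eta>0$ such that all the functions $\varphi_i+10\eta\beta(z_i)$ are plurisubharmonic. Let $t>0$ be so small that $t|\psi_i-\psi_j|\le\eta$ on all the sets $Y^i_3\cap Y^j_3$.

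Richberg's theorem [D1, §2] says that a continuous plurisubharmonic function on a Hermitian manifold can be uniformly approximated by smooth functions with an arbitrarily small loss of positivity. On each model, our functions form a precompact family in $C^0$. We can therefore choose smooth functions $p_i$ on $Y^i_4$, from a finite list, with
$$|p_i-\varphi_i-10\eta\beta(z_i)|\le\eta,\qquad dd^cp_i\ge-\tfrac t2\gamma_i.$$
Put $\phi_i=p_i-\varphi_i+t\psi_i$ on $Y^i_3\setminus E$. These functions have three properties.

* The form $\omega_0+dd^c\phi_i$ extends to the Kähler form $dd^cp_i+t\gamma_i\ge\frac t2\gamma_i$.
* The differences $\phi_i-\phi_j$ extend smoothly, with uniform bounds on all derivatives. This follows from Step 2, since $\varphi_i-\varphi_j$ is bounded and pluriharmonic.
* At a point with $|z_i|\ge5/2$ and $|z_j|<2$, we have $\phi_i\le\phi_j-7\eta$.

Let $\phi$ be the regularised maximum of the $\phi_i$, with parameter $\eta$ [D2, I.5.18]. The regularised maximum is smooth, convex and nondecreasing, and it commutes with adding a constant to all its arguments. It ignores any argument more than $2\eta$ below the largest.

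By the third property, $\phi$ is smooth on $Y\setminus E$. By the first two, $\omega_1=\omega_0+dd^c\phi$ extends to a Kähler form on $Y$ that is uniformly equivalent to each $\gamma_i$, with bounded derivatives. As currents, $dd^c\phi=\omega_1-\pi^*\omega_0+t[D]$. So $[\omega_1]=\pi^*[\omega_0]-t[D]$.

**Step 4: cutting off.** On $\{\rho\ge1\}$, the function $\phi$ is bounded with all derivatives, and $\omega_1$ is uniformly equivalent to $\omega_0$. Using a smoothing of $\rho$, choose a cut-off $\chi$ equal to $1$ on $\{\rho\le L\}$ and $0$ on $\{\rho\ge3L\}$, with derivatives $O(1/L)$. Then
$$\omega=\omega_0+dd^c(\chi\phi)=\chi\omega_1+(1-\chi)\omega_0+O(1/L)$$
extends to a Kähler form for large $L$. It is cohomologous to $\omega_1$ and satisfies (A2).

Bounded geometry and (A3) follow from the finiteness of the list of models. In each chart, $\Omega$ is $e^h$ times the pull-back of the Euclidean volume form. The function $h$ is uniformly bounded, and it is pluriharmonic because $\omega_0$ is Ricci-flat. Its derivatives on $Y$ are therefore uniformly bounded, which gives the rest of (A1). ∎

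## 7. Proof of Theorem 1(c)

The mean value inequality of Li and Schoen [LS] has the following consequence.

**(MV)** Let $q\ge0$ be a bounded subharmonic function on a complete Ricci-flat manifold. Suppose that, for every $\eta>0$, the proportion of $B(x,r)$ occupied by $\{q>\eta\}$ tends to $0$ as $r\to\infty$. Then $q=0$.

Let $n=2k$, and let $\sigma$ be the parallel holomorphic symplectic form of $M$. Invariant holomorphic forms extend to any resolution of a finite quotient [Fr], so $\sigma$ extends to $Y$. By (P), applied in the finitely many models, $\sigma$ is bounded with respect to $\omega$. It is therefore bounded with respect to $\hat\omega$.

At each point, write $\sigma=\sum_{i=1}^ks_i\,e^{2i-1}\wedge e^{2i}$ in a $\hat\omega$-unitary coframe, with $s_i\ge0$. Normalise $\sigma$ so that the corresponding numbers for $\omega_0$ all equal $1$. Since $\hat\omega^n=\Omega$, we have $\prod s_i=1$. Thus
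$$q=\sum s_i^2-k\ge0.$$
On a Ricci-flat Kähler manifold, Bochner's formula for the holomorphic form $\sigma$ shows that $\Delta_{\hat\omega}q$ is a positive multiple of $|\hat\nabla\sigma|^2$. By part (a), $q\to0$ as $\rho\to\infty$. By $(T_d)$ and (1), each set $\{\rho\le L\}$ has density tending to zero in large balls of $Y$.

So (MV) gives $q=0$. Hence $\sigma$ is parallel, and $\hat\omega$ is hyperkähler. ∎

## 8. Applications

We use the following standard properties of a gravitational instanton $Z$ of type ALE, ALF, ALG or ALH (see [CC]). Its injectivity radius is positive, and $\operatorname{vol}B(z,r)$ is comparable to $r^m$, uniformly in $z\in Z$ and $r\ge1$. In the ALH case it has one end, which converges exponentially, with all derivatives, to a flat cylinder $(0,\infty)\times\mathbb T^3$.

**Lemma 9.** *Condition $(H_{5/4})$ holds on Euclidean spaces, on compact Ricci-flat manifolds, on ALH gravitational instantons, and on finite products of these.*

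*Proof.* The Euclidean case follows from the explicit heat kernel, and the compact case from the spectral gap. On a product, the semigroup is the product of the semigroups of the factors. Pure second derivatives are then controlled by the hypothesis on each factor, and mixed ones are $O(s^{-1})$ by (F1).

Now let $Z$ be ALH. Let $x$ be the cylindrical coordinate, extended by $0$ to the compact part. Let $v=P_sg$, with $\|g\|\le1$ and $s\ge1$. By (F1) and the semigroup property,
$$\|\nabla v\|\le Cs^{-1/2},\qquad\|\Delta v\|\le Cs^{-1},\qquad\|\nabla\Delta v\|\le Cs^{-3/2}.$$
For integers $j\ge1$, put $e_j=\int_{\{x\le j\}}|\nabla v|^2$. Let $\bar v_j$ be the mean of $v$ on the connected slab $\{j\le x\le j+1\}$, and let $\chi$ cut off from $1$ to $0$ across this slab.

Integrate $\chi(v-\bar v_j)\Delta v$ by parts. Use the Poincaré inequality on the slab, and the bound $|v-\bar v_j|\le Cjs^{-1/2}$ on $\{x\le j+1\}$. This gives
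$$e_j\le C(e_{j+1}-e_j)+Cj^2s^{-3/2}.$$
So $e_j\le\vartheta e_{j+1}+Cj^2s^{-3/2}$ for a fixed $\vartheta<1$. Since $e_j$ grows at most linearly, iteration gives $e_j\le Cj^2s^{-3/2}$. Interior elliptic estimates then give $|\nabla^2v|\le C(1+x)s^{-3/4}$. This is $O(s^{-5/8})$ where $x\le s^{1/8}$.

Where $x\ge s^{1/8}$, lift to $(0,\infty)\times\mathbb R^3$ and apply the scaled Schauder estimate on a ball of radius $r=\frac12s^{1/8}$:
$$|\nabla^2v|\le C\big(r^{-1}\|\nabla v\|+\|\Delta v\|+r\|\nabla\Delta v\|\big)\le Cs^{-5/8}.\qquad∎$$

**Proof of Corollary 2.** An isometry of $\mathbb R^m\times K$ preserves the directions of lines, so it is a product of isometries of the two factors. Suppose that $g\ne1$ has a fixed point. Its fixed set in $\mathbb R^m$ is then a proper affine subspace, since otherwise $\rho$ would be bounded. So $\Sigma$ lies in finitely many sets of the form (hyperplane)$\,\times K$, and $(T_1)$ holds. Lemma 9 gives $(H_{5/4})$. ∎

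**Proof of Theorem 3.** *Existence.* Take $M=Z^k$ and $G=S_k$. The Hilbert–Chow map is a crepant resolution [Be], and $\mathcal O(-E)$ is relatively ample [Hai]. Both statements are local over $Z^k/S_k$, so they reduce to the case of $\mathbb C^2$.

The set $\Sigma$ is the union of the diagonals $\{z_i=z_j\}$. In a product of $k$ balls of radius $r\ge1$, the proportion of points with $\operatorname{dist}(z_i,z_j)\le2$ is at most $Cr^{-m}$. By doubling, $(T_m)$ holds. If $m=1$, Lemma 9 also gives $(H_{5/4})$. So $\Sigma$ is thin, and Theorem 1 provides the hyperkähler metrics. Their volume growth follows from (1) and $\hat\omega^n=\Omega$.

*Holonomy.* Suppose that $Z$ is simply connected and not flat, and put $Y=Z^{[k]}$. The group $\pi_1(Y\setminus E)=S_k$ surjects onto $\pi_1(Y)$, and small loops around $E$ represent the transpositions. So $Y$ is simply connected.

If the holonomy were reducible, the de Rham decomposition would give a parallel holomorphic 2-form not proportional to $\sigma$. By Berger's classification, it therefore suffices to show that every parallel holomorphic 2-form $\tau$ is a multiple of $\sigma$.

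The lift of $\tau$ to $Z^k\setminus\Sigma$ extends to $Z^k$ by Hartogs' theorem. It is $\omega_0$-bounded, by (P) applied to $\Sigma$ in the charts of Lemma 4. Write
$$\tau=\sum_ih_i\sigma_i+\sum_{i<j}\tau_{ij},$$
where $\sigma_i$ is the symplectic form of the $i$-th factor, and $\tau_{ij}$ is the component mixing the factors $i$ and $j$. The $h_i$ are bounded holomorphic functions, so they are constant by Yau's Liouville theorem. They are equal by symmetry. After subtracting a multiple of $\sigma$, we may assume that they vanish.

Let $\nabla$ be the connection of $\omega_0$. Since $\hat\nabla\tau=0$, Theorem 1(a) gives $\nabla^2\tau\to0$ as $\rho\to\infty$. Choose $z_1\in Z$ and $\xi,\xi'\in T_{z_1}Z$ whose curvature endomorphism $\operatorname{Rm}(\xi,\xi')$ is nonzero. It is a nonzero element of $\mathfrak{su}(2)$, so it is invertible. The Ricci identity then shows that $\tau_{1j}(z_1,\cdot)\to0$ as $\rho(z_1,\cdot)\to\infty$.

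The function $|\tau_{1j}(z_1,\cdot)|^2$ is bounded and subharmonic on $Z^{k-1}$. Each set $\{\rho(z_1,\cdot)\le L\}$ has density tending to zero in large balls of $Z^{k-1}$. By (MV), $\tau_{1j}(z_1,\cdot)=0$.

This holds for a nonempty open set of points $z_1$, so $\tau_{1j}=0$ everywhere. By symmetry, $\tau=0$. ∎
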